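\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Remark}[equation]{Remark}
\newtheorem{Example}[equation]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bv}{\mathbf{v}}
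\newcommand{\bw}{\mathbf{w}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vac}{|0\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Coulomb branches, tau functions, and Kac polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Coulomb branch of a Dynkin quiver gauge theory is a moduli space of maps to a flag variety, but for a general quiver it is defined only as the spectrum of a convolution algebra. We describe its functor of points for every quiver, every dimension vector and every framing. To a quiver we attach a pro-unipotent group $\mathcal U$, defined by vertex operators, and we prove that $\mathcal U$ is the classical limit of the positive part of the Muthiah--Weekes limit zastava. Every Coulomb branch is the scheme-theoretic intersection of the orbit of the vacuum under such a group with explicit linear conditions. The elements of $\mathcal U$ with finite tau function form exactly the disjoint union of all unframed Coulomb branches. For quivers without loops, $\mathcal U$ is an extension of a Kac--Moody loop group, and the kernel is measured by the non-constant terms of Kac polynomials. As an application, we prove a coefficientwise deletion--contraction inequality for Kac polynomials.
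\end{abstract}

\maketitle

\section{Introduction}

This paper builds on the work of Muthiah and Weekes \cite{MW}. For an arbitrary quiver, they assembled the quantized zastava spaces of Braverman, Finkelberg and Nakajima (BFN) into one algebra $\cA$, with a positive part $\cA^+$, and they computed its Hilbert series in terms of Kac polynomials. For a Dynkin quiver the classical limit of $\cA^+$ is the ring of functions on a unipotent loop group. That group is the source of the moduli interpretation of Coulomb branches in finite type. We construct the corresponding group for every quiver, with edge loops and multiple edges allowed, and we draw the same consequence from it.

Our main results are as follows:
\begin{enumerate}
\item We identify the classical limit of $\cA^+$ with the ring of functions on an explicit pro-unipotent group $\cU$, which we call the \emph{soliton group}.
\item We describe the functor of points of all quiver Coulomb branches and zastava spaces in terms of soliton groups. This includes all Kac--Moody affine Grassmannian slices of symmetric type.
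\item We compare $\cU$ with the loop group of the Kac--Moody unipotent group.
\item We prove a deletion--contraction inequality for Kac polynomials in arbitrary dimension vectors.
\end{enumerate}

\subsection{Coulomb branches and moduli spaces}
Let $Q$ be a quiver with vertex set $I$, and let $\cM(\bv)$ be the unframed Coulomb branch of dimension vector $\bv\in\NN^I$. For $Q$ of type ADE, $\cM(\bv)$ is the space of based maps of degree $\bv$ from $\mathbb P^1$ to the flag variety \cite{BFN2}. In type $A_1$ these are the rational functions of degree $\bv$ vanishing at infinity. By a theorem of Kronecker, rational functions are recognized among all series in $t^{-1}\CC[[t^{-1}]]$ by the vanishing of their large Hankel determinants.

Outside finite type, maps to the Kac--Moody flag variety are not enough. Already in affine type, $\cM(\bv)$ has extra points of Uhlenbeck type \cite{BFN2}. We show that Kronecker's description nevertheless survives for all quivers, once the group $t^{-1}\CC[[t^{-1}]]$ and the Hankel determinants are generalized correctly.

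\subsection{Main results}

\subsubsection{The soliton group} (See \S\ref{sec:group}.)
Let $\Lambda_\bm$ be the ring of polynomials in variables $x_{i,r}$, $1\le r\le m_i$, which are symmetric in each color $i\in I$. The graded dual $V$ of $\bigoplus_\bm\Lambda_\bm$ is a vertex algebra, with vacuum $\vac$ and one generator $\se_i$ for each vertex. If $Q$ has no loops, let $C\subset V$ be the Lie conformal algebra generated by the $\se_i$. (A vertex with loops contributes a sequence of generators; see Definition~\ref{def:C}.) The creation operators of $C$ form a Lie algebra $\fu$, and $\cU$ is its pro-unipotent group. This definition does not involve Coulomb branches.

The \emph{tau function} of $g\in\cU$ is the vector $\tau(g)=g\vac$. It is a collection of linear functionals $\tau_\bm(g)$ on the rings $\Lambda_\bm$. Let $B$ be the specialization of $\cA^+$ at $\hbar=0$ and zero masses. It is generated by fundamental monopole operators $\M_\bm(f)$ with $f\in\Lambda_\bm$.

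\begin{Theorem}\label{thm:A}
For every quiver there is an isomorphism $B\cong\CC[\cU]$ which takes $\M_\bm(f)$ to the matrix coefficient $g\mapsto\langle\tau_\bm(g),f\rangle$.
\end{Theorem}

\subsubsection{The functor of points} (See \S\ref{sec:points}.)
The following is our main theorem.

\begin{Theorem}\label{thm:B}
Let $Q$ be any quiver and let $\bv\in\NN^I$.
\begin{enumerate}[(a)]
\item For every commutative $\CC$-algebra $S$, there is a natural bijection
\[
\cM(\bv)(S)=\big\{g\in\cU(S)\ :\ \tau_\bm(g)=0\text{ for all }\bm\not\le\bv,\ \ \langle\tau_\bv(g),1\rangle\in S^\times\big\}.
\]
\item The set of $g\in\cU(\CC)$ such that $\tau_\bm(g)=0$ for all but finitely many $\bm$ is the disjoint union $\bigsqcup_{\bv}\cM(\bv)(\CC)$. The closure of $\cM(\bv)$ in $\cU$ is $\bigsqcup_{\bv'\le\bv}\cM(\bv')$.
\end{enumerate}
\end{Theorem}

Framed Coulomb branches have a similar description by affine linear equations on tau functions (Theorem~\ref{thm:framed}). Zastava spaces are described by a polynomiality condition, as in Drinfeld's definition of quasimaps (Theorem~\ref{thm:zastava}).

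\subsubsection{Kac polynomials} (See \S\ref{sec:kac}.)
Write $A_{Q,\alpha}(q)=\sum_s t^\alpha_sq^s$ for the Kac polynomial. The next result explains why the Kac--Moody group alone does not describe the Coulomb branch.

\begin{Theorem}\label{thm:C}
The Lie algebra $\fu$ has a decreasing filtration by ideals whose associated graded is a current algebra $t^{-1}\fl[t^{-1}]$. Here $\fl=\bigoplus_{\alpha,s}\fl_\alpha^s$ is a bigraded Lie algebra with $\dim\fl^s_\alpha=t^\alpha_s$.

If $Q$ has no loops, then $\fl^0$ is the positive part $\fn$ of the Kac--Moody algebra of $Q$. There is then a surjection
\[
\cU\twoheadrightarrow\exp\big(t^{-1}\widehat\fn[[t^{-1}]]\big),
\]
and it is an isomorphism if and only if every component of $Q$ is of type ADE.
\end{Theorem}

Here $\widehat\fn$ is the product of the positive root spaces. Soliton groups also behave well under operations on quivers. For an edge $e$ with distinct ends $i,j$, let $Q\setminus e$ be the quiver with $e$ deleted. Let $Q/e$ be obtained from $Q\setminus e$ by identifying $i$ with $j$.

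\begin{Theorem}\label{thm:D}
For every $\alpha\in\NN^I\setminus\{0\}$ we have $A_{Q,\alpha}-A_{Q\setminus e,\alpha}\in\NN[q]$. If $\alpha_i=\alpha_j\ge1$, so that $\alpha$ is also a dimension vector of $Q/e$, then
\[
A_{Q,\alpha}(q)-A_{Q\setminus e,\alpha}(q)-A_{Q/e,\alpha}(q)\in\NN[q].
\]
\end{Theorem}

When all $\alpha_i=1$, the Kac polynomial is a specialization of the Tutte polynomial, and the second difference is zero.

\subsection{Possible extensions}
We treat only commutative Coulomb branches at zero masses, over $\CC$. We do not describe the Poisson bracket or the quantization in terms of $\cU$. We also do not obtain a combinatorial basis of $\fl$. In particular, the problem of finding a positive combinatorial rule for all Kac polynomials is not solved here.

\subsection{Relation to other work}
The results on Coulomb branches that we use come from \cite{BFN1,BFN2,MW}, and are collected in \S\ref{ssec:recall}.

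Mirkovi\'c, Yang and Zhao \cite{MYZ} define zastava spaces of quivers as closures of explicit generic loci. Dong compared these with the BFN spaces; see \cite[\S1.1]{MW}. Our soliton formula \eqref{eq:soliton} is essentially their parametrization. The point of Theorem~\ref{thm:A} is that the closure of all these loci together is a single orbit of a group. Descriptions of Coulomb branches by transverse Hilbert schemes, and their limitations, are discussed in \cite{Web}.

Solitons as products of vertex operators, and tau functions as the orbit of a vacuum, go back to \cite{DJKM}. The vertex algebra $V$ is a free vertex algebra in the sense of Roitman \cite{Ro}. It generalizes the principal subspaces of Feigin and Stoyanovsky \cite{FS}, from whom we borrow the use of tensor powers of the level one module. Dotsenko and Mozgovoy \cite{DM} used $V$ and a Lie conformal algebra to compute Donaldson--Thomas invariants of symmetric quivers, and Proposition~\ref{prop:character} is an analogue for Kac polynomials.

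Two by-products of our arguments are already known. Positivity of Kac polynomials is due to Hausel, Letellier and Rodriguez-Villegas \cite{HLRV}. Commutativity and a PBW theorem for the closely related loop-nilpotent cohomological Hall algebra are due to Jindal and Negu\c t \cite{JN}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Quivers and symmetric polynomials}
Fix a finite quiver $Q=(I,E)$. Let $a_{ij}$ be the number of edges from $i$ to $j$, and put
\[
c_{ij}=2\delta_{ij}-a_{ij}-a_{ji},\qquad(\bm,\bm')=\sum_{i,j}c_{ij}m_im'_j,\qquad|\bm|=\sum_im_i .
\]
The set $\NN^I$ is ordered componentwise, and $\bm\vee\bm'$ denotes the componentwise maximum. We will use the monomials
\begin{equation}\label{eq:kappa}
\kappa_{ij}(x)=(-1)^{\delta_{ij}+a_{ij}}\,x^{c_{ij}},\qquad\text{which satisfy}\qquad\kappa_{ij}(x)=\kappa_{ji}(-x).
\end{equation}

Set $\Lambda_\bm=\CC[x_{i,r}:i\in I,\ 1\le r\le m_i]^{S_\bm}$, where $S_\bm=\prod_iS_{m_i}$. Put $\Lambda=\bigoplus_\bm\Lambda_\bm$ and $\Lambda_+=\bigoplus_{\bm\ne0}\Lambda_\bm$. A homogeneous $f\in\Lambda_\bm$ has \emph{charge} $\bm$ and \emph{weight} $\deg f+\frac12(\bm,\bm)$. In each charge the weights are bounded below and the weight spaces are finite-dimensional. For a bigraded space, $\ch$ records the charge by $z^\bm$ and the weight by a power of $q$.

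A multipartition $\lambda=(\lambda_i)_{i\in I}$ is determined by its vectors of column lengths $\bc_1\ge\bc_2\ge\cdots$ in $\NN^I$. We write $\ell(\lambda)=\bc_1$. Multipartitions are added row by row and ordered by dominance in each color. Note that
\begin{equation}\label{eq:length}
\mu\le\lambda\ \Longrightarrow\ \ell(\mu)\ge\ell(\lambda).
\end{equation}

\subsection{Coulomb branches and the limit zastava}\label{ssec:recall}
Let $\cM(\bv)$ be the BFN Coulomb branch of the group $\prod_i\mathrm{GL}_{v_i}$ acting on $\bigoplus_{e:i\to j}\Hom(\CC^{v_i},\CC^{v_j})$. Let $Z(\bv)$ be its zastava space, defined by the positive part of the affine Grassmannian \cite[\S3(ii)]{BFN2}.

The algebras $\cA(\bv)$, $\cA^+(\bv)$ and their limits $\cA$, $\cA^+$ of \cite{MW} are defined over $R=\CC[\hbar,\theta_e:e\in E]$. We specialize all the variables of $R$ to zero. Then $\cA(\bv)$ becomes $\CC[Z(\bv)]$, and we write $B(\bv)$ and $B$ for the specializations of $\cA^+(\bv)$ and $\cA^+$.

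A \emph{standard monomial of shape $\lambda$} is a product $\M_{\bc_1}(f_1)\cdots\M_{\bc_k}(f_k)$, where the $\bc_j$ are the nonzero columns of $\lambda$ and $f_j\in\Lambda_{\bc_j}$.

\begin{Proposition}[{\cite[\S\S2.2--2.7, 3.2, 4.3]{MW}}]\label{prop:MW}\mbox{}
\begin{enumerate}[(a)]
\item The commutative bigraded algebra $B$ is generated by elements $\M_\bm(f)$, $f\in\Lambda_\bm$. They are linear in $f$ and have the same bidegree as $f$, and $\M_0(1)=1$. The surjection $B\to B(\bv)$ kills $\M_\bm(f)$ for $\bm\not\le\bv$, and is bijective in charges $\le\bv$.

\item $B(\bv)$ is a subalgebra of $\CC[Z(\bv)]$, and $\CC[Z(\bv)]$ is generated by $B(\bv)$ and $\Lambda_\bv$. Let $[\bv]$ be the $I$-colored set of pairs $a=(i,r)$ with $1\le r\le v_i$, and write $i_a=i$. Then $\CC[Z(\bv)]$ embeds in $\CC(w_a,\su_a:a\in[\bv])$, with $\Lambda_\bv$ embedded via $x_a\mapsto w_a$ and
\begin{equation}\label{eq:GKLO}
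\M_\bm(f)=\sum_{\Gamma}f(w_\Gamma)\prod_{a\in\Gamma}\su_a\prod_{a\in\Gamma,\ b\notin\Gamma}\frac{(w_b-w_a)^{a_{i_ai_b}}}{(w_a-w_b)^{\delta_{i_ai_b}}}.
\end{equation}
The sum is over subsets $\Gamma\subset[\bv]$ with $m_i$ elements of each color $i$.

\item Let $B^{\le\lambda}$ be the span of the standard monomials of shapes $\le\lambda$. Then $B^{\le\lambda}B^{\le\mu}\subset B^{\le\lambda+\mu}$. There is a basis of $B$, each member of which is a linear combination of standard monomials of a single shape $\lambda$, such that the members with $\ell(\lambda)\le\bv$ map to a basis of $B(\bv)$.

\item We have $\ch B=\Exp\big(\frac{q}{1-q}\sum_\alpha A_{Q,\alpha}(q^{-1})z^\alpha\big)$.

\item The specialization of $\cA$ is $\Lambda_\infty\otimes B$, where $\Lambda_\infty$ is the polynomial ring on the coefficients of series $p_i(z)\in1+z^{-1}\Lambda_\infty[[z^{-1}]]$, $i\in I$. Extend $\M_\bm$ linearly over $\Lambda_\infty$. The kernel of $\Lambda_\infty\otimes B\twoheadrightarrow\CC[Z(\bv)]$ is generated by the $\M_\bm(f)$ with $\bm\not\le\bv$, together with the $\M_\bm(F)$ for which $\bm\le\bv$ and $F$ lies in the kernel of
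\begin{equation}\label{eq:dressing}
\Lambda_\infty\otimes\Lambda_\bm\to\CC[w_a:a\in[\bv]],\qquad p_i(z)\mapsto\prod_{r\le v_i}(1-w_{i,r}z^{-1}),\quad x_{i,r}\mapsto w_{i,r}.
\end{equation}
\end{enumerate}
\end{Proposition}

\begin{Remark}
In \cite{MW} these statements are made over $R$. The algebras there have $R$-bases lifting bases of their associated graded pieces, and each piece of $\gr\cA^+(\bv)$ is an $R$-direct summand of the corresponding piece of $\gr\cA(\bv)$. So the statements survive specialization.
\end{Remark}

The central cocharacter of the gauge group acts trivially on the matter representation. Its monopole operator $\mathsf r=\M_\bv(1)=\prod_a\su_a$ is therefore invertible on $\cM(\bv)$, and multiplication by $\mathsf r$ translates the affine Grassmannian by this cocharacter. Every dominant coweight becomes non-negative after enough translations. Together with \eqref{eq:GKLO}, this gives
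\begin{equation}\label{eq:localize}
\CC[\cM(\bv)]=\CC[Z(\bv)][\mathsf r^{-1}],\qquad\M_\bv(f)=f\,\mathsf r\quad(f\in\Lambda_\bv).
\end{equation}

\subsection{Solitons}
We regard $\Sym\Lambda_+$ as the ring of polynomial functions on the space of linear maps $\tau:\Lambda\to\CC$ which take $1\in\Lambda_0$ to $1$. The restriction of $\tau$ to $\Lambda_\bm$ is denoted by $\tau_\bm$.

\begin{Definition}
Take colors $i_1,\dots,i_n\in I$, distinct numbers $w_1,\dots,w_n$, and numbers $y_1,\dots,y_n$. The associated \emph{soliton} is the functional
\begin{equation}\label{eq:soliton}
\langle\tau_\bm,f\rangle=\sum_\Gamma f(w_\Gamma)\prod_{a\in\Gamma}y_a\prod_{\substack{a,b\in\Gamma\\a<b}}\kappa_{i_ai_b}(w_a-w_b),
\end{equation}
where $\Gamma$ runs over the subsets of $\{1,\dots,n\}$ with $m_i$ elements of each color $i$. Let $\cI\subset\Sym\Lambda_+$ be the ideal of polynomials vanishing on all solitons.
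\end{Definition}

\begin{Lemma}\label{lem:solitons}
The map $f\mapsto\M_\bm(f)$ induces an isomorphism $\Sym\Lambda_+/\cI\cong B$.
\end{Lemma}

\begin{proof}
For $a\ne b$ in $[\bv]$, put $k(a,b)=(w_a-w_b)^{\delta_{i_ai_b}}(w_b-w_a)^{-a_{i_ai_b}}$. Then $k(a,b)k(b,a)=\kappa_{i_ai_b}(w_a-w_b)$. In the coordinates $w_a$ and $y_a=\su_a\prod_{b\ne a}k(a,b)^{-1}$, formula \eqref{eq:GKLO} becomes \eqref{eq:soliton}. By Proposition~\ref{prop:MW}(b), a polynomial maps to zero in $B(\bv)$ exactly when it vanishes on the solitons colored by $[\bv]$. By part (a), $B$ is generated by the $\M_\bm(f)$ and embeds in $\prod_\bv B(\bv)$.
\end{proof}

\subsection{Vertex algebras}
We write $Y(a,z)=\sum_na_{(n)}z^{-n-1}$, and $\partial$ for the translation operator. The following facts are standard \cite{Kac3,LL}. We have $a_{(-1)}\vac=a$ and $a_{(n)}\vac=0$ for $n\ge0$, and
\begin{gather}
(\partial a)_{(n)}=-n\,a_{(n-1)},\qquad[\partial,a_{(n)}]=-n\,a_{(n-1)},\label{eq:sesqui}\\
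[a_{(k)},b_{(l)}]=\sum_{n\ge0}\binom kn(a_{(n)}b)_{(k+l-n)}.\label{eq:commutator}
\end{gather}
The vertex subalgebra generated by a set $X$ is spanned by the vectors
\begin{equation}\label{eq:span}
a^1_{(n_1)}\cdots a^k_{(n_k)}\vac,\qquad a^j\in X,\ n_j\in\ZZ.
\end{equation}

\section{The soliton group}\label{sec:group}

\subsection{The vertex algebra of a quiver}
Let $V=\bigoplus_\bm V_\bm$ be the bigraded dual of $\Lambda$, with the same conventions for charge and weight. Let $\vac\in V_0$ be dual to $1$. Let $\se_i$ be evaluation at $0$ on the ring $\CC[x_{i,1}]$ of charge the $i$-th basis vector. Let $\partial$ be dual to the operator $D=\sum_{i,r}\partial/\partial x_{i,r}$. For $a\in V_\bm$, $b\in V_{\bm'}$ and $f\in\Lambda_{\bm+\bm'}$, define
\begin{equation}\label{eq:Y}
\langle Y(a,z)b,f\rangle=\big\langle a\otimes b,\ f(x+z,x')\,K(x+z,x')\big\rangle,\qquad K(x,x')=\prod_{i,r,j,s}\kappa_{ij}(x_{i,r}-x'_{j,s}).
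\end{equation}
Here $K(x+z,x')$ is expanded in non-negative powers of $x$ and $x'$. The following is well known, cf.~\cite{DM}; we include the proof to fix signs.

\begin{Lemma}
$V$ is a vertex algebra. If $a$ and $b$ have weights $h$ and $h'$, then $a_{(n)}b$ has weight $h+h'-n-1$.
\end{Lemma}

\begin{proof}
The function $K$ is homogeneous of degree $(\bm,\bm')$. This gives the weight of $a_{(n)}b$, and shows that $a_{(n)}b=0$ for $n\gg0$. The vacuum axioms are clear, and $[\partial,Y(a,z)]=\partial_zY(a,z)$ because $K$ is translation invariant.

For locality, consider
\[
\big\langle a\otimes b\otimes c,\ f(x+z,x'+w,x'')\,K(x+z,x'+w)\,K(x+z,x'')\,K(x'+w,x'')\big\rangle.
\]
This lies in $\CC[z^{\pm1},w^{\pm1},(z-w)^{-1}]$, and its pole order along $z=w$ is bounded in terms of $a$ and $b$ alone. Its expansion for $|z|>|w|$ is $\langle Y(a,z)Y(b,w)c,f\rangle$. By \eqref{eq:kappa}, its expansion for $|w|>|z|$ is $\langle Y(b,w)Y(a,z)c,f\rangle$.
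\end{proof}

Put $\sigma_i(y)=\vac+y\,\se_i$. Iterating \eqref{eq:Y} shows that
\begin{equation}\label{eq:product}
Y(\sigma_{i_1}(y_1),w_1)\cdots Y(\sigma_{i_n}(y_n),w_n)\vac
\end{equation}
is the expansion of the soliton \eqref{eq:soliton} in the region $|w_1|\gg\dots\gg|w_n|$.

\subsection{Definition of the group}

\begin{Definition}\label{def:C}
For $i\in I$, define $\eps_{i,1},\eps_{i,2},\dots\in V$ by the equation
\begin{equation}\label{eq:eps}
\exp\Big(\sum_{k\ge1}y^k(\eps_{i,k})_{(-1)}\Big)\vac=\sigma_i(y).
\end{equation}
Let $C\subset V$ be the smallest subspace which contains all $\eps_{i,k}$ and is closed under $\partial$ and under the products $a_{(n)}b$ for $n\ge0$.
\end{Definition}

The coefficient of $y^k$ on the left of \eqref{eq:eps} is $\eps_{i,k}$ plus terms involving only the $\eps_{i,l}$ with $l<k$. So the $\eps_{i,k}$ exist, are unique, and are bihomogeneous. We have $\eps_{i,1}=\se_i$. If there is no loop at $i$, then $\kappa_{ii}(z)=-z^2$, so $(\se_i)_{(-1)}\se_i=0$ and $\eps_{i,k}=0$ for $k\ge2$. The space $C$ is bigraded, and all its charges are nonzero.

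By \eqref{eq:sesqui} and \eqref{eq:commutator}, the operators $a_{(n)}$ with $a\in C$ and $n<0$ form the Lie algebra
\[
\fu=\{a_{(-1)}:a\in C\},
\]
and those with $n\ge0$ span a Lie algebra $\fu_+$ which kills $\vac$. Applying $\fu$ to $\vac$ identifies it with $C$ as a bigraded space. Under this identification,
\begin{equation}\label{eq:bracket}
[a,b]=\sum_{n\ge0}\frac{(-1)^n}{(n+1)!}\,\partial^{n+1}(a_{(n)}b).
\end{equation}

For a commutative $\CC$-algebra $S$, let $\widehat C(S)=\prod_{\bm,h}C_{\bm,h}\otimes S$, where $C_{\bm,h}$ is the piece of charge $\bm$ and weight $h$. A given bidegree is a sum of bidegrees of $C$ and $V$ in only finitely many ways. Hence $\widehat C(S)$ is a pro-nilpotent Lie algebra, and it acts on $\Hom_\CC(\Lambda,S)$.

\begin{Definition}
The \emph{soliton group} $\cU=\cU_Q$ is the affine group scheme with $\cU(S)=\exp\widehat C(S)$. For $g\in\cU(S)$ we set $\tau(g)=g\vac\in\Hom_\CC(\Lambda,S)$.
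\end{Definition}

Thus $\CC[\cU]=\Sym C^\vee$, where $C^\vee$ is the bigraded dual of $C$.

\begin{Lemma}\label{lem:closed}
The homomorphism $\tau^*:\Sym\Lambda_+\to\CC[\cU]$ is surjective. The linear parts of the elements of its kernel form the annihilator of $C$ in $\Lambda_+$.
\end{Lemma}

\begin{proof}
We have $\exp(a_{(-1)})\vac=\vac+a+\cdots$. So for $f\in\Lambda_\bm$, the function $\tau^*f$ is the restriction of $f$ to $C$ plus a sum of products of coordinates of smaller charge. Surjectivity follows by induction on $|\bm|$. The second claim follows by comparing cotangent spaces at the identity.
\end{proof}

\subsection{Identification with the limit zastava}
By Lemmas~\ref{lem:solitons} and~\ref{lem:closed}, it remains to show that the same polynomials vanish on solitons and on the orbit $\cU\vac$. We do this by linearizing both conditions in tensor powers of $V$.

Fix $N\ge1$. For $a\in V$ put
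\[
\Delta a=\sum_{r=1}^N\vac^{\otimes(r-1)}\otimes a\otimes\vac^{\otimes(N-r)}\in V^{\otimes N}.
\]
The modes of $\Delta a$ are the modes of $a$ acting diagonally. The map $\Delta$ commutes with $\partial$ and with the products $a_{(n)}b$ for $n\ge0$. Let $P_N\subset V^{\otimes N}$ be the vertex subalgebra generated by the $\Delta\eps_{i,k}$, or equivalently by $\Delta C$.

\begin{Proposition}\label{prop:PN}\mbox{}
\begin{enumerate}[(a)]
\item $P_N=U(\fu)\vac^{\otimes N}$.
\item $P_N$ is generated as a vertex algebra by the coefficients of the polynomials $\sigma_i(y)^{\otimes N}$, $i\in I$.
\end{enumerate}
\end{Proposition}

\begin{proof}
By \eqref{eq:span} we have $P_N=U(\fu+\fu_+)\vac^{\otimes N}$. The PBW theorem gives $U(\fu+\fu_+)=U(\fu)U(\fu_+)$, and $\fu_+$ kills the vacuum. This proves (a).

The $N$-th tensor power of \eqref{eq:eps} is
\[
\exp\Big(\sum_{k\ge1}y^k(\Delta\eps_{i,k})_{(-1)}\Big)\vac^{\otimes N}=\sigma_i(y)^{\otimes N}.
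\]
So the coefficient of $y^k$ in $\sigma_i(y)^{\otimes N}$ equals $\Delta\eps_{i,k}$ plus an element of the vertex subalgebra generated by the $\Delta\eps_{i,l}$ with $l<k$. Part (b) follows by induction on $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
A polynomial in $\Sym\Lambda_+$ of degree at most $N$ has the form $\tau\mapsto\langle\tau^{\otimes N},F\rangle$ for some $F\in\Lambda^{\otimes N}$. We show that it lies in $\ker\tau^*$, respectively in $\cI$, if and only if $F$ annihilates $P_N$.

The polynomial lies in $\ker\tau^*$ if and only if
\[
\big\langle\exp(\xi)\vac^{\otimes N},F\big\rangle=0\qquad\text{for all }\xi\in\fu,
\]
with $\xi$ acting diagonally. Rescaling $\xi$, this says that $\langle\xi^k\vac^{\otimes N},F\rangle=0$ for all $\xi$ and all $k\ge0$. The powers $\xi^k$ span $U(\fu)$. By Proposition~\ref{prop:PN}(a), the condition says that $F$ annihilates $P_N$.

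By Proposition~\ref{prop:PN}(b) and \eqref{eq:span}, the space $P_N$ is spanned by the coefficients in $y$ and $w$ of the series
\[
Y\big(\sigma_{i_1}(y_1)^{\otimes N},w_1\big)\cdots Y\big(\sigma_{i_n}(y_n)^{\otimes N},w_n\big)\vac^{\otimes N},
\]
taken over all sequences of colors. This series is the $N$-th tensor power of \eqref{eq:product}. Its pairing with $F$ is therefore the expansion of the rational function $\langle\tau^{\otimes N},F\rangle$, where $\tau$ is the soliton \eqref{eq:soliton}. A rational function is zero if and only if its expansion is zero. So $F$ annihilates $P_N$ if and only if our polynomial lies in $\cI$.

Hence $\ker\tau^*=\cI$, and $\CC[\cU]\cong\Sym\Lambda_+/\cI\cong B$.
\end{proof}

From now on we identify $B$ with $\CC[\cU]$.

\section{Coulomb branches as spaces of tau functions}\label{sec:points}

\subsection{Unframed Coulomb branches}

\begin{Lemma}\label{lem:kernel}\mbox{}
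\begin{enumerate}[(a)]
\item The kernel of $B\to B(\bv)$ is generated by the $\M_\bm(f)$ with $\bm\not\le\bv$.
\item Every product $\M_\bm(f)\M_{\bm'}(f')$ lies in the ideal generated by the $\M_\bc(f'')$ with $\bc\ge\bm\vee\bm'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Consider the basis of Proposition~\ref{prop:MW}(c). Its members with $\ell(\lambda)\not\le\bv$ lie in the ideal in (a), and this ideal lies in the kernel. The other members map to a basis of $B(\bv)$. This proves (a).

In (b), the product lies in $B^{\le\lambda}$, where $\lambda$ is the sum of the one-column multipartitions with columns $\bm$ and $\bm'$. We have $\ell(\lambda)=\bm\vee\bm'$. By \eqref{eq:length}, every standard monomial of shape $\le\lambda$ begins with a factor $\M_\bc(f'')$ with $\bc\ge\bm\vee\bm'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By \eqref{eq:localize}, the ring $B(\bv)[\mathsf r^{-1}]$ contains $\Lambda_\bv$. By Proposition~\ref{prop:MW}(b) it therefore contains $\CC[Z(\bv)]$, and so
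\[
\CC[\cM(\bv)]=B(\bv)[\mathsf r^{-1}].
\]
By Theorem~\ref{thm:A} and Lemma~\ref{lem:kernel}(a), $\Spec B(\bv)$ is the closed subscheme of $\cU$ defined by $\tau_\bm=0$ for $\bm\not\le\bv$. On it we have $\mathsf r=\langle\tau_\bv,1\rangle$. This proves (a).

Now let $g\in\cU(\CC)$, and suppose that $\Sigma=\{\bm:\tau_\bm(g)\ne0\}$ is finite. It contains $0$. Let $\bm,\bm'$ be maximal elements of $\Sigma$, and choose $f,f'$ such that $\M_\bm(f)\M_{\bm'}(f')$ does not vanish at $g$. By Lemma~\ref{lem:kernel}(b), the set $\Sigma$ contains some $\bc\ge\bm\vee\bm'$. Hence $\bm=\bm'$. So $\Sigma$ has a greatest element $\bv$, and $g\in\Spec B(\bv)$.

In $B(\bv)$ we have $\M_\bv(f)^2=\M_\bv(f^2)\M_\bv(1)$, by \eqref{eq:localize}. Since $\tau_\bv(g)\ne0$, it follows that $\langle\tau_\bv(g),1\rangle\ne0$. Thus $g\in\cM(\bv)$, and $\bv$ is determined by $g$.

Finally, $B(\bv)$ is a domain by Proposition~\ref{prop:MW}(b), so $\Spec B(\bv)$ is the closure of its open subset $\cM(\bv)$. The preceding argument shows that its $\CC$-points are those of the $\cM(\bv')$ with $\bv'\le\bv$.
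\end{proof}

\begin{Corollary}
The Zariski tangent space to $\cM(\bv)$ at $g$ is
\[
\big\{a\in\widehat C(\CC)\ :\ \big(a_{(-1)}\tau(g)\big)_\bm=0\text{ for all }\bm\not\le\bv\big\}.
\]
\end{Corollary}

\begin{proof}
Apply Theorem~\ref{thm:B}(a) to the dual numbers, trivializing the tangent bundle of $\cU$ by right translations.
\end{proof}

\begin{Example}
In type $A_1$ the Lie algebra $\fu$ is abelian, with basis $\se_{(-n-1)}$, $n\ge0$. For $g=\exp(\sum_ns_n\se_{(-n-1)})$, the number $\langle\tau_m(g),1\rangle$ is the Hankel determinant $\det(s_{k+l})_{0\le k,l<m}$, up to sign. Theorem~\ref{thm:B} is then Kronecker's criterion for $\sum_ns_nt^{-n-1}$ to be a rational function.

For the quiver with one vertex and one loop, $\kappa=1$ and $V$ is a commutative ring. The finite tau functions are the products $\prod_a(1+y_a\,e^{w_a\partial}\se)$ with all $y_a\ne0$. These are the Chow forms of effective zero-cycles on $\CC\times\CC^\times$.
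\end{Example}

\subsection{Framed Coulomb branches}
Let $\cM(\bv,\bw)$ be the Coulomb branch with framing $\bw\in\NN^I$. If $Q$ has no loops, these are the Kac--Moody affine Grassmannian slices. Let $Q^\bw$ be the quiver obtained by adding a vertex $\infty$ and $\bw_i$ edges $\infty\to i$. Let $\widehat\bv=(\bv,1)$, and write $x_\infty\in\Lambda_{\widehat\bv}$ for the variable of color $\infty$.

\begin{Theorem}\label{thm:framed}
$\cM(\bv,\bw)$ is the closed subscheme of $\cU_{Q^\bw}$ defined by
\[
\tau_\bm=0\quad(\bm\not\le\widehat\bv),\qquad\langle\tau_{\widehat\bv},1\rangle=1,\qquad\langle\tau_{\widehat\bv},x_\infty\rangle=0.
\]
\end{Theorem}

\begin{proof}
The gauge group of $(Q^\bw,\widehat\bv)$ is the direct product of $\prod_{i\in I}\mathrm{GL}_{v_i}$ with the diagonal scalars, and the scalars act trivially. Coulomb branches are compatible with products \cite[\S3(vii)]{BFN1}. Hence
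\[
\cM(\widehat\bv)=\cM(\bv,\bw)\times\Spec\CC[x_\infty,\mathsf r^{\pm1}].
\]
So $\cM(\bv,\bw)$ is cut out of $\cM(\widehat\bv)$ by $\mathsf r=1$ and $x_\infty=0$. Now use Theorem~\ref{thm:B}(a) and the identity $\M_{\widehat\bv}(x_\infty)=x_\infty\mathsf r$.
\end{proof}

\subsection{Zastava spaces}

\begin{Theorem}\label{thm:zastava}
An $S$-point of $Z(\bv)$ is the same as an element $g\in\cU(S)$ together with monic polynomials $P_i(z)\in S[z]$ of degrees $v_i$, subject to the following conditions:
\begin{enumerate}[(i)]
\item $\tau_\bm(g)=0$ for $\bm\not\le\bv$;
\item for all $\bm\le\bv$, $f\in\Lambda_\bm$ and $i\in I$, the series
\[
P_i(z)\,\Big\langle\tau_\bm(g),\ \frac{f}{\prod_{r\le m_i}(z-x_{i,r})}\Big\rangle\in S((z^{-1}))
\]
is a polynomial in $z$.
\end{enumerate}
\end{Theorem}

\begin{proof}
By Theorem~\ref{thm:A}, an $S$-point of $\Spec(\Lambda_\infty\otimes B)$ is an element $g\in\cU(S)$ together with series $p_i(z)\in1+z^{-1}S[[z^{-1}]]$.

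Fix $\bm\le\bv$, and let $p_i'(z)=p_i(z)\prod_{r\le m_i}(1-x_{i,r}z^{-1})^{-1}$. The ring $\Lambda_\infty\otimes\Lambda_\bm$ is a polynomial ring over $\Lambda_\bm$ on the non-constant coefficients of the $p'_i(z)$. The map \eqref{eq:dressing} takes these coefficients, up to sign, to the elementary symmetric functions of the variables $w_{i,r}$ with $m_i<r\le v_i$. So its kernel is generated by the coefficients of $z^{-k}$ in $p_i'(z)$ for $k>v_i-m_i$.

Put $P_i(z)=z^{v_i}p_i(z)$. The equations of Proposition~\ref{prop:MW}(e) now become (i) and (ii). The case $\bm=0$ of (ii) says that $P_i$ is a polynomial.
\end{proof}

\section{The soliton group and Kac polynomials}\label{sec:kac}

\subsection{The character of $C$}
Let $h_i$ be the operator on $V$ dual to multiplication by $\sum_rx_{i,r}$, and put $h=\sum_ih_i$. These operators lower the weight, and $[h,\partial]=|\bm|$ on $V_\bm$.

\begin{Lemma}\label{lem:heisenberg}
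The subspace $C$ is stable under each $h_i$. If $\bm\ne0$ and $X\subset V_\bm$ is a graded subspace stable under $h$ and $\partial$, then $X=\CC[\partial]\otimes X^h$, where $X^h=X\cap\ker h$. In particular $\ch X^h=(1-q)\ch X$.
\end{Lemma}

\begin{proof}
Extend multiplication by $\sum_rx_{i,r}$ to a derivation of $\Sym\Lambda_+$. On solitons it acts as the vector field $\sum_{a:\,i_a=i}w_ay_a\,\partial/\partial y_a$. So it preserves $\cI$, and hence the space of linear parts of elements of $\cI$. By Lemma~\ref{lem:closed}, that space is the annihilator of $C$. This proves the first claim.

The second claim is the usual description of a module over the Weyl algebra on which $h$ acts locally nilpotently.
\end{proof}

\begin{Proposition}\label{prop:character}
$C$ is a free $\CC[\partial]$-module. The piece of $C/\partial C\cong C^h$ of charge $\alpha$ and weight $1-s$ has dimension $t^\alpha_s$.
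\end{Proposition}

\begin{proof}
By Theorem~\ref{thm:A} we have $\ch B=\Exp(\ch C)$. Comparing with Proposition~\ref{prop:MW}(d) and using Lemma~\ref{lem:heisenberg}, we get $\ch C^h=\sum_\alpha qA_{Q,\alpha}(q^{-1})z^\alpha$.
\end{proof}

\subsection{Comparison with the Kac--Moody loop group}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $\fl=C/\partial C$, which is a Lie algebra under the product $a_{(0)}b$. Let $\fl^s$ be its part of weight $1-s$. By Proposition~\ref{prop:character}, $\fl^s=0$ for $s<0$ and $\dim\fl^s_\alpha=t^\alpha_s$.

Let $F^s\subset C$ be the $\CC[\partial]$-submodule generated by the elements of weight at most $1-s$. Then $F^0=C$ and $F^s/F^{s+1}=\CC[\partial]\otimes\fl^s$. If $a,b\in C$ have weights $1-s$ and $1-s'$, then $a_{(n)}b\in F^{s+s'+n}$. By \eqref{eq:sesqui}, the $F^s$ form a filtration by ideals which is compatible with all the products.

In the associated graded, the only surviving product of elements of $\fl$ is the one with $n=0$. So $\gr C$ is the current conformal algebra of $\fl$. By \eqref{eq:sesqui} and \eqref{eq:bracket}, the map $\partial^na/n!\mapsto at^{-n-1}$ identifies $\gr\fu$ with $t^{-1}\fl[t^{-1}]$.

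Suppose now that $Q$ has no loops. Then $C$ is generated by the $\se_i$, so the Lie algebra $\fl^0$ is generated by their images. The degrees of the Serre relations are not roots, so their Kac polynomials vanish \cite{Kac1}. Hence the Serre relations hold in $\fl^0$. By the Gabber--Kac theorem \cite[Theorem 9.11]{Kac2}, we obtain a surjection $\fn\to\fl^0$. It is an isomorphism because $t^\alpha_0=\dim\fn_\alpha$, by Hausel's theorem \cite{Hau}.

The quotient map $C\to C/F^1$ now gives the stated surjection of groups. It is injective if and only if all Kac polynomials are constant. For a positive root $\alpha$, the polynomial $A_{Q,\alpha}$ has degree $1-\frac12(\alpha,\alpha)$ \cite{Kac1}. So injectivity holds exactly when there are no imaginary roots, that is, when every component of $Q$ is of type ADE.
\end{proof}

\subsection{Deletion and contraction}
Fix an edge $e:i\to j$ with $i\ne j$. We decorate objects attached to $Q\setminus e$ with $'$, and objects attached to $Q/e$ with $''$.

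For each $\bm$ put $\Pi_\bm=\prod_{r,s}(x_{j,s}-x_{i,r})\in\Lambda_\bm$. Let $\rho:V\to V'$ be dual to multiplication by the $\Pi_\bm$. Since $\frac12(\bm,\bm)'=\frac12(\bm,\bm)+m_im_j$, the map $\rho$ preserves charge and weight. It commutes with $h$ and with $\partial$.

\begin{Lemma}\label{lem:deletion}
$\rho$ is a homomorphism of vertex algebras, and $\rho(C)=C'$.
\end{Lemma}

\begin{proof}
From \eqref{eq:kappa} we have
\[
\Pi_{\bm+\bm'}(x,x')\,K(x,x')=\Pi_\bm(x)\,\Pi_{\bm'}(x')\,K'(x,x').
\]
As $\Pi_\bm$ is translation invariant, \eqref{eq:Y} shows that $\rho$ is a homomorphism. It fixes each $\se_k$. By the uniqueness in \eqref{eq:eps}, it takes the generators of $C$ to those of $C'$.
\end{proof}

Let $o$ be the vertex of $Q/e$ obtained from $i$ and $j$. We identify the dimension vectors of $Q/e$ with those $\bm\in\NN^I$ for which $m_i=m_j$. The number of loops at $o$ is $a_{ii}+a_{jj}+\nu-1$, where $\nu=a_{ij}+a_{ji}\ge1$. It follows that
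\begin{equation}\label{eq:contractkappa}
\kappa''_{ok}=\kappa_{ik}\kappa_{jk}\quad(k\ne o),\qquad\kappa''_{oo}=\kappa_{ii}\kappa_{jj}\kappa_{ij}\kappa_{ji}.
\end{equation}
In particular, the two bilinear forms agree on these dimension vectors.

For $m_i=m_j$, the substitution $x_{i,r}=x_{j,r}=x_{o,r}$ is a surjection $\Lambda_\bm\to\Lambda''_\bm$. Its dual is an injection $\iota:V''\to V$, which preserves charge and weight and commutes with $\partial$.

\begin{Lemma}\label{lem:contraction}
We have $\iota(C'')\subset C$, and $\iota(C'')$ is stable under $h$. Moreover, $\rho\circ\iota=0$ in every charge $\bm$ with $m_i=m_j\ge1$.
\end{Lemma}

\begin{proof}
Take a soliton $\tau''$ for $Q/e$. Replace each of its points $(w,y)$ of color $o$ by a point of color $i$ and a point of color $j$, with parameters
\[
\big(w+\epsilon^2,\ (-1)^{a_{ij}}\epsilon^\nu y\big)\qquad\text{and}\qquad\big(w,\ \epsilon^\nu\big).
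\]
For small $\epsilon\ne0$ this gives a soliton $\tau_\epsilon$ for $Q$. Note that $\kappa_{ij}(\epsilon^2)=(-1)^{a_{ij}}\epsilon^{-2\nu}$.

Let $\epsilon\to0$ in \eqref{eq:soliton}. A subset $\Gamma$ which contains exactly one point of some pair contributes $O(\epsilon^\nu)$. By \eqref{eq:contractkappa}, the remaining terms converge to those of $\iota(\tau'')$. So every element of $\cI$ vanishes at $\iota(\tau'')$, and therefore pulls back to an element of $\cI''$. Passing to linear parts and using Lemma~\ref{lem:closed}, we get $\iota(C'')\subset C$.

Next, $h\circ\iota=\iota\circ(h''+h''_o)$, so $\iota(C'')$ is stable under $h$ by Lemma~\ref{lem:heisenberg}. Finally, $\Pi_\bm$ vanishes under the substitution $x_{i,r}=x_{j,r}$ as soon as $m_i=m_j\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $X$ be the kernel of $\rho:C_\alpha\to C'_\alpha$. It is stable under $h$ and $\partial$. By Lemmas~\ref{lem:deletion} and~\ref{lem:heisenberg} and Proposition~\ref{prop:character}, the graded dimension of $X^h$ is
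\[
q\big(A_{Q,\alpha}(q^{-1})-A_{Q\setminus e,\alpha}(q^{-1})\big).
\]
This proves the first claim.

Suppose that $\alpha_i=\alpha_j\ge1$. By Lemma~\ref{lem:contraction}, $\iota(C''_\alpha)$ is a subspace of $X$ which is stable under $h$ and $\partial$. So $\iota(C''_\alpha)^h\subset X^h$. By Lemma~\ref{lem:heisenberg}, the graded dimension of $\iota(C''_\alpha)^h$ is $(1-q)$ times that of $C''_\alpha$. By Proposition~\ref{prop:character} for $Q/e$, this is $qA_{Q/e,\alpha}(q^{-1})$. The second claim follows.
\end{proof}

\begin{Example}
Let $Q$ be the Kronecker quiver and $\delta=(1,1)$. Then $Q/e$ has one vertex and one loop, and $\eps''_{o,k}=\frac{(-1)^{k-1}}{k}(\se''_o)^k$ has weight $0$. By \eqref{eq:Y} and \eqref{eq:contractkappa}, $\iota$ is a homomorphism of vertex algebras. So for $(w,y)\in\CC\times\CC^\times$, the vector
\[
\vac+y\,e^{w\partial}\iota(\se''_o)
\]
is the tau function of $g=\exp\big(\sum_ky^k(e^{w\partial}\iota\eps''_{o,k})_{(-1)}\big)\in\cU(\CC)$. By Theorem~\ref{thm:B}, these elements form a surface in $\cM(\delta)$; it consists of the points of Uhlenbeck type. Since $\log g$ lies in the completion of $F^1$, the whole surface maps to the identity of the Kac--Moody loop group.
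\end{Example}

\begin{thebibliography}{DJKM}

\bibitem[BFN1]{BFN1}
A.~Braverman, M.~Finkelberg and H.~Nakajima, \emph{Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. \textbf{22} (2018), 1071--1147.

\bibitem[BFN2]{BFN2}
A.~Braverman, M.~Finkelberg and H.~Nakajima, \emph{Coulomb branches of $3d$ $\mathcal N=4$ quiver gauge theories and slices in the affine Grassmannian}, Adv. Theor. Math. Phys. \textbf{23} (2019), 75--166.

\bibitem[DJKM]{DJKM}
E.~Date, M.~Jimbo, M.~Kashiwara and T.~Miwa, \emph{Transformation groups for soliton equations}, in Nonlinear integrable systems: classical theory and quantum theory, World Scientific, 1983.

\bibitem[DM]{DM}
V.~Dotsenko and S.~Mozgovoy, \emph{DT invariants from vertex algebras}, arXiv:2108.10338.

\bibitem[FS]{FS}
B.~Feigin and A.~Stoyanovsky, \emph{Quasi-particles models for the representations of Lie algebras and geometry of flag manifold}, arXiv:hep-th/9308079.

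\bibitem[Ha]{Hau}
T.~Hausel, \emph{Kac's conjecture from Nakajima quiver varieties}, Invent. Math. \textbf{181} (2010), 21--37.

\bibitem[HLRV]{HLRV}
T.~Hausel, E.~Letellier and F.~Rodriguez-Villegas, \emph{Positivity for Kac polynomials and DT-invariants of quivers}, Ann. of Math. \textbf{177} (2013), 1147--1168.

\bibitem[JN]{JN}
S.~Jindal and A.~Negu\c t, \emph{The loop-nilpotent cohomological Hall algebra}, arXiv:2607.23544.

\bibitem[K1]{Kac1}
V.~Kac, \emph{Root systems, representations of quivers and invariant theory}, in Invariant theory (Montecatini, 1982), Lecture Notes in Math. \textbf{996}, Springer, 1983.

\bibitem[K2]{Kac2}
V.~Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

\bibitem[K3]{Kac3}
V.~Kac, \emph{Vertex algebras for beginners}, second edition, American Mathematical Society, 1998.

\bibitem[LL]{LL}
J.~Lepowsky and H.~Li, \emph{Introduction to vertex operator algebras and their representations}, Birkh\"auser, 2004.

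\bibitem[MYZ]{MYZ}
I.~Mirkovi\'c, Y.~Yang and G.~Zhao, \emph{Loop Grassmannians of quivers and affine quantum groups}, arXiv:1810.10095.

\bibitem[MW]{MW}
D.~Muthiah and A.~Weekes, \emph{Coulomb branches, quantized zastavas, Kac polynomials, and shuffle algebras}, arXiv:2607.24711.

\bibitem[Ro]{Ro}
M.~Roitman, \emph{Combinatorics of free vertex algebras}, J. Algebra \textbf{255} (2002), 297--323.

\bibitem[We]{Web}
B.~Webster, \emph{On the geometry of Coulomb branches}, arXiv:2607.15177.

\end{thebibliography}

\end{document}
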